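# The exact minimal stress energy of plane three-phase composites

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the least stress energy of a plane composite of three well-ordered isotropic phases, for all volume fractions and all average stresses. The third phase may be elastic or void. The answer involves an elliptic integral of the first kind. For a void third phase, this completes the solution begun by Cherkaev and Dzierżanowski and disproves their conjecture on the low-porosity region: in part of that region no laminate of finite rank is optimal. We also obtain the G-closure of three isotropic plane conductors at fixed volume fractions.

## 1. Introduction

Three isotropic phases have bulk and shear compliances
$$0<K_1<K_2<K_3\le\infty,\qquad 0<L_1<L_2<L_3\le\infty .$$
Either $K_3,L_3$ are both finite, or both are infinite and phase 3 is *void*. For $A\in\mathbb R^{2\times2}$ put
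$$\mathbf s=A_{11}+A_{22}+\mathrm i(A_{21}-A_{12}),\qquad \mathbf d=A_{11}-A_{22}+\mathrm i(A_{21}+A_{12}),$$
so that $4\det A=|\mathbf s|^2-|\mathbf d|^2$. The phase energies are
$$U_i(A)=\tfrac12\big(K_i|\mathbf s|^2+L_i|\mathbf d|^2\big).$$
For void, $U_3(0)=0$ and $U_3=\infty$ elsewhere. We identify $z=(x,y)$ with $\operatorname{diag}(x,y)$ and write $s=x+y$, $d=x-y$.

Fix $m_i>0$ with $\sum m_i=1$. The problem is to compute
$$U_*(z)=\inf\sum_i\int_{\Omega_i}U_i(\tau).$$
The infimum runs over measurable partitions of the unit torus with $|\Omega_i|=m_i$, and over symmetric divergence-free $\tau\in L^2$ with mean $z$. In [CD], $U_*(1,\varrho)$ is called $U_*(\varrho)$. By symmetry it suffices to consider $z\in\Pi=\{s\ge0,\ d\ge0\}$.

After a quarter-turn of the cell, the admissible stresses are exactly the Hessian fields $z+D^2\Phi$ with $\Phi$ periodic. Let $\widetilde U(z)\le U_*(z)$ be the same infimum over all gradient fields $z+Du$, $u\in H^1(\mathbb T^2;\mathbb R^2)$.

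### Previous results

- The Hashin–Shtrikman bulk bound [HS] is attained when $m_1$ exceeds a threshold found by Gibiansky and Sigmund [GS]. Albin, Cherkaev and Nesi [ACN] attained its anisotropic conductivity version in a range of parameters.
- For conductors, Nesi [N] and Cherkaev [C] gave stronger bounds for small $m_1$. For an ideal third conductor, Cherkaev and Zhang [CZ] solved the anisotropic problem outside one region. The recent paper [CG] treats isotropic composites with an ideal conductor.
- For two elastic phases and void, Cherkaev and Dzierżanowski [CD] gave formulas and matching laminates in the high-porosity regions A, B, C, A′, B′, C′; see also [BCD]. They conjectured that their bounds in regions D, D′ are exact. In region E they left the bound open and conjectured that the laminates $L(13,2,1)$ are optimal.

The high-porosity lower bounds of [CD] assume that $\det\tau$ has constant sign, a property quoted from conductivity theory [AN]. Admissible stresses need not have it, as $z+c\cos(2\pi\xi_1)\,e_2\otimes e_2$ shows.

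### What is new

1. We find $U_*$ for all volume fractions and all loads, including region E. The third phase need not be void (Theorem 1).
2. No sign assumption is used. In particular, the high-porosity formulas of [CD] become unconditional (Corollary 3).
3. Optimal structures can require infinite rank, and the $L(13,2,1)$ conjecture is false (Theorem 2 and Corollary 3).
4. We determine the G-closure of three isotropic plane conductors (Corollary 4).

Call a continuous $F$ *quasiconvex* if $\int_{\mathbb T^2}F(A+Du)\ge F(A)$ for all $A$ and all smooth periodic $u$. The only non-classical result we use is the following theorem on the Burkholder–Šverák function. Its restriction to Hessians is due to Guerra [G].

**Theorem B** (Agazzi et al. [A+, Theorem 1]). *Put $a_+=\mathbf s/2$ and $a_-=\mathbf d/2$. The function equal to $|a_+|^2-|a_-|^2$ when $|a_+|+|a_-|\le1$, and to $2|a_+|-1$ otherwise, is quasiconvex on $\mathbb R^{2\times2}$.*

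## 2. Results

For a parameter $\alpha$ write $k_i=K_i+\alpha$ and $l_i=L_i-\alpha$, with $1/k_3=1/l_3=0$ for void. Given also $\sigma,\delta$, define $z_i=(x_i,y_i)$ by
$$s_i=\sigma/k_i,\qquad d_i=\delta/l_i. \tag{1}$$

**Initial data.** For $\beta\in(-K_1,L_1)$ take $\alpha=\beta$ and
$$\sigma_0=\Big(\frac1{k_1}-\frac1{k_3}\Big)^{-1},\quad \delta_0=\Big(\frac1{l_1}-\frac1{l_3}\Big)^{-1},\quad \lambda_i=\frac{\sigma_0^2}{2k_i}+\frac{\delta_0^2}{2l_i}.$$
The points (1) then satisfy $z_1-z_3=(1,0)$ and $z_2-z_3=\big(\mu,\frac{p-q}2\big)$, where
$$p=\frac{K_3-K_2}{K_3-K_1}\,\frac{k_1}{k_2},\qquad q=\frac{L_3-L_2}{L_3-L_1}\,\frac{l_1}{l_2},\qquad \mu=\frac{p+q}2\in(0,1).$$
For void, the first factors in $p$ and $q$ are $1$.

As $\beta$ increases, $p$ increases from $0$ and $q$ decreases to $0$. So $p=q$ at a unique value $\beta_*$. Let $z_i^*$ be the corresponding points, let $z_*=\sum m_iz_i^*$, and put $\omega_*=d(z_*)/s(z_*)$. For void, $\omega_*=1$ and
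$$p(\beta_*)=\gamma:=\frac{K_1+L_1}{K_2+L_2}.$$

**The flow.** Let $\beta\in[\beta_*,L_1)$, and let $(j,\varepsilon)$ be $(1,1)$ or $(3,-1)$. Put $t_{\max}=\beta+K_1$ if $j=1$, and $t_{\max}=L_2-\beta$ if $j=3$. For $0\le t<t_{\max}$ set
$$\alpha=\beta-\varepsilon t,\quad \kappa=\varepsilon\Big(\frac1{k_j}-\frac1{k_2}\Big),\quad \ell=\varepsilon\Big(\frac1{l_j}-\frac1{l_2}\Big),\quad \varphi=\arctan\sqrt{\kappa/\ell},$$
$$\theta(t)=\theta(0)-\frac12\int_0^t\sqrt{\kappa\ell}\,,\qquad \sigma=\frac{R\cos\theta}{\sqrt\kappa},\qquad \delta=\frac{R\sin\theta}{\sqrt\ell}. \tag{2}$$
The constants $R>0$ and $\theta(0)\in(0,\pi/2)$ are fixed by $\sigma(0)=\sigma_0$, $\delta(0)=\delta_0$. Unless phase $j$ is void, $1/(\kappa\ell)$ is a quartic in $t$, so the integral is elliptic of the first kind.

Define $z_2(t)$ and $z_j(t)$ by (1), and put
$$\psi=\varepsilon(\theta-\varphi),\quad \chi=\theta+\varphi,\quad P=\cot\psi,\quad Q=-\varepsilon\cot\chi,\quad V=P+Q,$$
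$$B_t(z)=\sigma s+\delta d-2\alpha xy+\lambda_2-\frac{\sigma^2}{2k_2}-\frac{\delta^2}{2l_2}.$$
The $\lambda_i$ keep their initial values. We use $P,Q,V$ only while $\psi>0$ and $\theta\ge0$.

**The stopping rule.** For $\beta\in(\beta_*,L_1)$ put
$$n=\min\{m_1/\mu,\ m_3/(1-\mu)\}.$$
Choose $j=1$ if the minimum is the second number, and $j=3$ otherwise. Define
$$r_2(t)=m_2-n\frac{P(t)-P(0)}{V(0)},\qquad r_j(t)=m_1+m_3-n-n\frac{Q(t)-Q(0)}{V(0)}.$$
These will be the amounts of phases 2 and $j$ not yet used at time $t$. Let $T\ge0$ be the first time at which $r_2r_j\theta=0$; it exists by Lemma 6. At $t=T$ put
$$\Delta=(1-r_2-r_j)^2-4r_2r_j,\qquad a,b=\tfrac12\Big(1+r_2-r_j\pm\sqrt{\max(\Delta,0)}\Big),\quad a\ge b,$$
$$z_\beta=\big(x_j+a(x_2-x_j),\ y_j+b(y_2-y_j)\big),\qquad \omega(\beta)=\frac{d(z_\beta)}{s(z_\beta)}.$$

**Theorem 1.** *We have $U_*=\widetilde U$. Let $z\in\Pi$ have $s>0$ and $\omega:=d/s\le\omega_*$, and let $\beta$ range over $(\beta_*,L_1)$.*

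*(a) If $\omega=\omega(\beta)$ for some $\beta$ with $\Delta\ge0$, then*
$$U_*(z)=\frac{s^2}{s(z_\beta)^2}\Big(B_T(z_\beta)-\sum_i m_i\lambda_i\Big).$$

*(b) If $\omega<\omega(\beta)$ for all $\beta$, then*
$$U_*(z)=\frac{s^2}2\Big(\sum_i\frac{m_i}{K_i+L_1}\Big)^{-1}-2L_1xy. \tag{3}$$

*(c) In the remaining case, either $\omega=\omega_*$ and $U_*(z)=\big(s/s(z_*)\big)^2\sum m_iU_i(z_i^*)$, or phase 3 is void and*
$$U_*(z)=\frac{s^2}2\Big(\frac{m_1}{K_1+L_1}+\frac{m_2}{K_2+L_2}\Big)^{-1}-2L_2xy. \tag{4}$$

*The loads with $d/s\ge\omega_*$ are obtained by exchanging $K_i\leftrightarrow L_i$ and $s\leftrightarrow d$.*

In case (a), the optimal structure starts from a simple laminate of phases 1 and 3. Infinitesimal layers of phases 2 and $j$ are then added alternately in orthogonal directions. A final step uses the remaining material.

**Theorem 2.** *In case (a), suppose that $T>0$ and that phase $j$ is not void. Then no laminate of finite rank is optimal, whatever its lamination directions.*

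**Corollary 3.** *Let phase 3 be void.*

*(i) The formulas of [CD] in regions A, B, C, A′, B′, C′ are the minima over all microstructures.*

*(ii) If $m_1>\gamma(1-m_2)$ and $|\varrho|>0$ is small enough, then no finite-rank laminate is optimal for the load $(1,\varrho)$. These points lie in region E, so the $L(13,2,1)$ conjecture is false.*

For conductivities $0<c_1<c_2<c_3<\infty$, let $U_c$ denote $U_*$ with $K_i=L_i=c_i$. Define $U_{1/c}$ likewise, with the phases renumbered.

**Corollary 4.** *The G-closure of these conductors at fractions $m_i$ consists exactly of the symmetric positive definite tensors whose eigenvalues $g_1,g_2$ satisfy, for all real $x,y$,*
$$g_1x^2+g_2y^2\ge U_c(x,y),\qquad x^2/g_1+y^2/g_2\ge U_{1/c}(x,y).$$

## 3. Identities along the flow

Put $W_i=U_i+\lambda_i$ and
$$X=x_2,\quad Y=y_j,\quad h=y_2-y_j,\quad w=\varepsilon(x_j-x_2),\quad e_i=\tfrac12(1/k_i+1/l_i).$$
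Thus $(X,Y)$ is joined vertically to $z_2$ and horizontally to $z_j$. Primes denote $d/dt$.

**Lemma 5.** *Along the flow,*
$$h=\tfrac R2\sqrt{\kappa+\ell}\,\sin\psi,\qquad w=\tfrac R2\sqrt{\kappa+\ell}\,\sin\chi, \tag{5}$$
$$\sigma'=-\varepsilon(X+Y),\quad \delta'=\varepsilon(X-Y),\quad X'=\varepsilon e_2h,\quad Y'=e_jw, \tag{6}$$
$$\psi'=-e_j\sin2\varphi,\qquad \chi'=\varepsilon e_2\sin2\varphi. \tag{7}$$
*While $\psi>0$ and $\theta\ge0$,*
$$V>0,\qquad P'=VY'/h,\qquad Q'=\varepsilon VX'/w. \tag{8}$$
*Moreover,*
$$\partial_tB_t(z)=2\varepsilon(x-X)(y-Y), \tag{9}$$
$$W_i(z)-B_t(z)=\tfrac12k_i(s-s_i)^2+\tfrac12l_i(d-d_i)^2. \tag{10}$$
*Identity (10) holds for $i\in\{2,j\}$, and at $t=0$ for all three phases. For void, its right side means $0$ at $z=0$ and $\infty$ elsewhere.*

*Proof.* We have $s_j-s_2=\varepsilon\sigma\kappa$ and $d_j-d_2=\varepsilon\delta\ell$. Hence $2h=\varepsilon(\delta\ell-\sigma\kappa)$ and $2w=\sigma\kappa+\delta\ell$, which is (5).

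Next, $\kappa'/\kappa=\varepsilon(1/k_2+1/k_j)$ and $\ell'/\ell=-\varepsilon(1/l_2+1/l_j)$. Differentiating (2) gives
$$\sigma'=\tfrac12\delta\ell-\tfrac\varepsilon2(s_2+s_j)=-\varepsilon(X+Y),\qquad \delta'=-\tfrac12\sigma\kappa+\tfrac\varepsilon2(d_2+d_j)=\varepsilon(X-Y).$$
Therefore $s_2'=\varepsilon h/k_2$, $d_2'=\varepsilon h/l_2$, $s_j'=w/k_j$ and $d_j'=-w/l_j$. This proves (6).

Since $\kappa+\ell=2\varepsilon(e_j-e_2)$, we have
$$\varphi'=\varepsilon(e_2+e_j)\sin\varphi\cos\varphi,\qquad \theta'=\varepsilon(e_2-e_j)\sin\varphi\cos\varphi .$$
This gives (7). Then (8) follows from $V=\sin2\varphi/(\sin\psi\sin\chi)$ and $h/w=\sin\psi/\sin\chi$.

By (6),
$$\partial_t(\sigma s+\delta d-2\alpha xy)=2\varepsilon\big[(x-X)(y-Y)-XY\big].$$
The derivative of $\sigma^2/2k_i+\delta^2/2l_i$ is $s_i\sigma'+d_i\delta'+2\varepsilon x_iy_i$. This is the preceding expression evaluated at $z_i$, so it equals $-2\varepsilon XY$ for $i\in\{2,j\}$. Identity (9) follows. It also follows that $\lambda_i-\sigma^2/2k_i-\delta^2/2l_i$, which vanishes at $t=0$ for every $i$, is the same function for $i=2$ and $i=j$. Completing squares gives (10). ∎

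Suppose $\theta\ge0$ and $\psi\ge0$ on an interval $[0,T]$. Then $\sigma,w>0$ and $\delta,h\ge0$ there, and
$$\varepsilon X\text{ and }Y\text{ are nondecreasing},\qquad X-Y=d_2+h\ge0,\qquad X+Y>0. \tag{11}$$
For the last inequality, note that $X+Y=s_3+w$ if $j=3$. If $j=1$, then $X+Y$ is nondecreasing and starts at $s_3(0)+\mu$.

**Lemma 6.** *For $\beta\in(\beta_*,L_1)$ the stopping time exists, $T<t_{\max}$, and $\psi>0$ on $[0,T]$. If $\theta(T)=0$, then $j=3$. The functions $\Delta$ and $\omega$ are continuous in $\beta$. Finally, $\omega(\beta)>0$ if $\Delta>0$, and $\omega(\beta)=0$ otherwise.*

*Proof.* We have $\psi(0)>0$ because $h(0)=(p-q)/2>0$. While $r_2\ge0$, the function $P=\cot\psi$ is bounded above, so $\psi$ stays above a positive constant.

If $j=1$, it follows that $0<\varphi<\theta\le\theta(0)<\pi/2$ before stopping, whereas $\varphi\to\pi/2$ as $t\to t_{\max}$. If $j=3$, then $\varphi=\theta+\psi$ stays above a positive constant before stopping, whereas $\varphi\to0$ as $t\to t_{\max}$. This proves the first two assertions.

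The functions $r_2,r_j,\theta$ have strictly negative $t$-derivatives, except that $r_2\equiv m_2$ when phase $j$ is void. So $T$ is continuous in $\beta$ for fixed $j$. Where $m_1/\mu=m_3/(1-\mu)$, both choices of $j$ give $T=0$ and the same $\Delta$ and $z_\beta$. Hence $\Delta$ and $z_\beta$ are continuous.

At $t=T$ we have $1-r_2-r_j=nV(T)/V(0)>0$. There are two cases.

- If $r_2r_j=0$, then $\Delta>0$ and $z_\beta=r_2z_2+r_jz_j+(1-r_2-r_j)(X,Y)$. By (11) and $h>0$, this point has $s,d>0$.
- Otherwise $\theta=0$, so $z_2=(X,X)$ and $z_3=(Y,Y)$ with $X>Y\ge0$. Then $s(z_\beta)>0$ and $d(z_\beta)=(a-b)(X-Y)$.

The remaining assertions follow. ∎

## 4. The lower bound

Write $u^\pm=\max(\pm u,0)$. For $A\in\mathbb R^{2\times2}$, let $\pi(A)=(x,y)$ be the point with
$$(s,d)=(\operatorname{Re}\mathbf s,|\mathbf d|)\ \text{ if }j=1,\qquad (s,d)=(|\mathbf s|,|\mathbf d|)\ \text{ if }j=3.$$
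On $\Pi$, the map $\pi$ is the identity.

The next lemma extends Tartar's separately convex functions $u^+v^+$ [T] to all matrices. The first extension is closely related to Šverák's function [Š] and to the half-plane example in [G, §3].

**Lemma 7.** *For constants $X\ge|Y|$, and with $(x,y)=\pi(A)$, the following function is quasiconvex:*
$$G_{X,Y}(A)=\begin{cases}(x-X)^+(y-Y)^++\tfrac14(\operatorname{Im}\mathbf s)^2,& j=1,\\[2pt] (X-x)^+(y-Y)^++\tfrac12(X-Y)|\mathbf d|,& j=3.\end{cases}$$

*Proof.* Let $\Gamma(u,v)=(u+v)^+(u-v)^+$. It is even in $v$ and nonincreasing in $|v|$. Rescaling Theorem B shows that
$$2N|\mathbf s|+\Gamma(N-|\mathbf s|,|\mathbf d|) \tag{12}$$
is quasiconvex for every $N\ge0$.

Quasiconvexity is preserved by translations, by adding affine functions, by suprema, and by locally uniform limits. It is also preserved by $A\mapsto A\operatorname{diag}(1,-1)$, which exchanges $\mathbf s$ and $\mathbf d$. Put $S=X+Y$ and $D=X-Y$.

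For $j=3$, take $N=D$ and exchange $\mathbf s$ and $\mathbf d$. Then replace $\mathbf s$ by $\mathbf s-Se^{\mathrm i\eta}$ and maximize over $\eta$. The result is
$$2D|\mathbf d|+\Gamma(D-|\mathbf d|,|\mathbf s|-S)=4G_{X,Y}.$$

For $j=1$, replace $\mathbf s$ by $\mathbf s-N$ in (12), subtract $2N^2-2N\operatorname{Re}\mathbf s$, and let $N\to\infty$. Since
$$|\mathbf s-N|=N-\operatorname{Re}\mathbf s+\frac{(\operatorname{Im}\mathbf s)^2}{2N}+O(N^{-2}),$$
the limit is $(\operatorname{Im}\mathbf s)^2+\Gamma(\operatorname{Re}\mathbf s,|\mathbf d|)$. Now replace $(\mathbf s,\mathbf d)$ by $(\mathbf s-S,\mathbf d-De^{\mathrm i\eta})$ and maximize over $\eta$. The result is again $4G_{X,Y}$. ∎

**Proposition 8.** *Take $\beta\in[\beta_*,L_1)$, either value of $j$, and any $T\in[0,t_{\max})$ such that $\theta,\psi\ge0$ on $[0,T]$. Put*
$$f(z)=B_0(z)+2\int_0^T\big(\varepsilon(x-X(t))\big)^+\big(y-Y(t)\big)^+\,dt .$$
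*Then $\widetilde U(z)\ge f(z)-\sum m_i\lambda_i$ for $z\in\Pi$. Moreover, $f(z)=B_T(z)$ whenever $\varepsilon(x-X(T))\ge0$ and $y\ge Y(T)$.*

*Proof.* By (11), the open quadrants
$$C_t=\{\varepsilon(x-X(t))>0,\ y>Y(t)\}$$
decrease with $t$. Let $t(z)=\sup\{t\le T:z\in C_t\}$, with $\sup\emptyset=0$. By (9),
$$f(z)=B_{t(z)}(z), \tag{13}$$
and $f=B_T$ on $\overline{C_T}$.

By (10) and (13), $f\le W_2$ and $f\le W_j$ everywhere. Outside $C_0$ we also have $f=B_0\le W_{4-j}$. We next prove strict inequality for this remaining phase inside $C_0$.

*Case $j=1$.* We claim that $W_3>f$ on $C_0$. For void this holds because $0\notin C_0$. Otherwise let $z_3=z_3(0)$, which is not in $C_0$. Since $X\ge x_3$ and $Y\ge y_3$, for $z\in C_0$ we have
$$\begin{aligned}W_3-f&\ge W_3-B_0-2T(x-x_3)(y-y_3)\\&=\tfrac12k_3(T)(s-s_3)^2+\tfrac12l_3(T)(d-d_3)^2>0 .\end{aligned}$$

*Case $j=3$.* We claim that $W_1>f$ on the bounded set $C_0\cap\Pi$. If not, $W_1-f$ attains its minimum over $\Pi$ at some $z\in C_0\cap\Pi$. Put $t=t(z)$ and $\hat z=z+\eta(1,\pm1)\in\Pi$, with $\eta>0$.

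The inequality $u^+v^+\ge uv-u^-v^-$, together with $z\in\overline{C_t}$, gives $f(\hat z)\ge B_t(\hat z)-2t\eta^2$. By minimality and (13),
$$(W_1-B_t)(\hat z)\ge(W_1-B_t)(z)-2t\eta^2 .$$
So the $s$- and $d$-derivatives of $W_1-B_t$ at $z$ are nonnegative. With all coefficients taken at time $t$, this says
$$k_1s\ge\sigma=k_2s_2>0,\qquad l_1d\ge\delta=l_2d_2 .$$
Since $0<k_1<k_2$, $l_1<l_2$, $l_2>0$ and $d\ge0$, we get $s>s_2$ and $d\ge d_2$. Thus $x>X(t)$, contradicting $z\in\overline{C_t}$.

*Extension to matrices.* Define
$$F(A)=-2\beta\det A+2\int_0^TG_{X(t),Y(t)}(A)\,dt+\begin{cases}\sigma_0\operatorname{Re}\mathbf s+\delta_0|\mathbf d|,&j=1,\\ \sigma_0|\mathbf s|+\delta(T)|\mathbf d|,&j=3.\end{cases} \tag{14}$$
The determinant is a null Lagrangian and the last term is convex. By Lemma 7 and (11), $F$ is quasiconvex.

If $j=3$, then $\delta(T)+\int_0^T(X-Y)\,dt=\delta_0$ by (6). Hence $F=f\circ\pi$ and $W_i-F=(W_i-f)\circ\pi$. If $j=1$, then $F=f\circ\pi-\frac12\alpha(T)(\operatorname{Im}\mathbf s)^2$, so
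$$W_i-F=(W_i-f)\circ\pi+\tfrac12k_i(T)(\operatorname{Im}\mathbf s)^2 .$$
For void, only $A=0$ needs checking. In both cases $F\le W_i$ for all $i$.

Since $F$ has quadratic growth, its quasiconvexity inequality extends to $H^1$. For every partition and every $u$,
$$\sum_i\int_{\Omega_i}U_i(z+Du)+\sum_im_i\lambda_i\ge\int F(z+Du)\ge F(z)=f(z).\qquad∎$$

## 5. Matching microstructures

An *orthogonal laminate* with mean $z$ is a probability measure on $\mathbb R^2$ obtained from the point mass $[z]$ by finitely many splittings. Each splitting replaces an atom by two atoms that differ in only one coordinate and have the same total mass and barycentre as the original. Each final atom is assigned to a phase, with void allowed only at $0$.

Thus $\nu=\nu_1+\nu_2+\nu_3$, and its energy is $\sum\int U_i\,d\nu_i$. A *limit laminate* is a weak limit of such triples with a fixed mean and uniformly bounded supports. The mean of any function affine in each coordinate, such as $B_t$, is its value at $z$.

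**Lemma 9.** *If a limit laminate has mean $z$ and phase masses $m_i$, then $U_*(z)$ is at most its energy.*

*Proof.* Consider a splitting of $(x,y)$ into $(x_+,y)$ and $(x_-,y)$. On a rectangle where the Hessian field equals $(x,y)$, add
$$D^2\big(\eta^2\zeta(\xi)g(\xi_1/\eta)\big)=\zeta\, g''(\xi_1/\eta)\operatorname{diag}(1,0)+O(\eta).$$
Here $g$ is periodic, $g''$ takes the values $x_\pm-x$, and $\zeta$ is a cutoff equal to $1$ on a slightly smaller rectangle. The other coordinate is treated in the same way.

Iterating gives uniformly bounded admissible fields. Outside a set of arbitrarily small area, they take exactly the prescribed values, in nearly the prescribed proportions. Relabelling sets of small area then corrects the volume fractions at small cost.

For void we must also ensure that the field vanishes on an area of at least $m_3$. To do so, first split a small mass $\eta_0$ of phase 1 equally according to
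$$(x,y)\to(2x,2y),\ (2x,0),\ (0,2y),\ (0,0).$$
This creates extra mass $\eta_0/4$ at $0$, at cost $O(\eta_0)$. Take all other errors much smaller than $\eta_0$, and let $\eta_0\to0$. ∎

**Proposition 10.** *If $\beta\in(\beta_*,L_1)$ and $\Delta\ge0$, there is a limit laminate with mean $z_\beta$, phase masses $m_i$ and energy $B_T(z_\beta)-\sum m_i\lambda_i$.*

*Proof.* The construction is a continuous staircase laminate (compare [F]), followed by the rectangle construction of [GS].

*The staircase.* Start from the *nucleus*
$$\nu^0=\mu[z_1(0)]+(1-\mu)[z_3(0)],$$
whose mean is $(X(0),Y(0))$. Define
$$V(t)\nu^t=V(0)\nu^0+\int_0^t\big(P'\,[z_2]+Q'\,[z_j]\big), \tag{15}$$
where mass placed at $z_i$ belongs to phase $i$. We claim that $\nu^t$ is a limit laminate with mean $(X(t),Y(t))$.

Take a fine partition $(t_k)$ of $[0,t]$ with step $\eta$. Split $(X_{k+1},Y_{k+1})$ horizontally into $z_j(t_{k+1})$ and $(X_k,Y_{k+1})$. Split the latter vertically into $z_2(t_k)$ and $(X_k,Y_k)$. These splittings are possible by (11) and $h,w>0$. By (8), the fractions split off are $\eta Q'/V+O(\eta^2)$ and $\eta P'/V+O(\eta^2)$. This is an Euler scheme for (15), and it converges as $\eta\to0$.

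By (9), $\partial_tB_t$ vanishes at $(X,Y)$. Using (8) and (10),
$$\big(V\,B_t(X,Y)\big)'=P'B_t(z_2)+Q'B_t(z_j)=P'W_2(z_2)+Q'W_j(z_j).$$
At $t=0$, (10) gives $\sum\int W_i\,d\nu^0_i=B_0(X,Y)$. Comparing with (15),
$$\sum_i\int W_i\,d\nu_i^t=B_t(X(t),Y(t)). \tag{16}$$

*The last step.* Since $\Delta\ge0$, we have $0\le b\le a\le1$, $ab=r_2$ and $(1-a)(1-b)=r_j$. Split $z_\beta$ horizontally and then vertically into
$$z_2,\quad z_j,\quad (X,Y),\quad (x_j,y_2),$$
all taken at time $T$. The weights are $r_2$, $r_j$, $a(1-b)$ and $(1-a)b$. Assign the first two atoms to phases 2 and $j$, and replace the third by $\nu^T$.

If $r_2r_j=0$, the fourth weight vanishes. Otherwise $\delta(T)=0$, so $(x_j,y_2)=(Y,X)$ and $B_T$ is symmetric in $x,y$. In that case replace the fourth atom by the reflection of $\nu^T$ in the diagonal.

The copies of $\nu^T$ have total weight $1-r_2-r_j=nV(T)/V(0)$. So the nuclei have total weight $n$. By the definitions of $n,r_2,r_j$, the phase masses are $m_i$. By (10) and (16), $\sum\int W_i\,d\nu_i=B_T(z_\beta)$. ∎

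Two further families are needed at the ends of the parameter interval. The first uses the squares of [GS] and the coating principle of [ACN]. The second is the region A construction of [CD], now with an unconditional lower bound.

### Family D

We have
$$U_i+2L_1\det=\tfrac12(K_i+L_1)|\mathbf s|^2+\tfrac12(L_i-L_1)|\mathbf d|^2 .$$
By Cauchy–Schwarz, the right side of (3) is therefore a lower bound for $\widetilde U$.

Let $\bar s_i$ be the limit of $s_i(0)$ as $\beta\uparrow L_1$. Put $\bar X=\bar s_2/2$, $\bar Y=\bar s_3/2$ and $\bar\mu=\bar X-\bar Y$. A laminate attains (3) if phase 1 lies on the line $s=\bar s_1$, phase 2 at $(\bar X,\bar X)$, and phase 3 at $(\bar Y,\bar Y)$.

Take $\eta\in[0,1]$ and $u,v\ge0$ such that
$$(1-\bar\mu)(u+v)+uv=m_3/m_2,\qquad m':=m_1-m_2\bar\mu(u+v)\ge0. \tag{17}$$
Form a *core* with masses $m_2,\ m_2v,\ m_2u,\ m_2uv$ at
$$(\bar X,\bar X),\quad(\bar X,\bar Y),\quad(\bar Y,\bar X),\quad(\bar Y,\bar Y).$$
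Assign the diagonal points to phases 2 and 3. Split $(\bar X,\bar Y)$ into phase 1 at $(\bar Y+1,\bar Y)$ and phase 3 at $(\bar Y,\bar Y)$. Split $(\bar Y,\bar X)$ symmetrically.

Laminate the core with mass $\eta m'$ of phase 1 having the same $y$ as the core's mean. Laminate the result with mass $(1-\eta)m'$ of phase 1 having the same $x$ as its mean. Choose both new atoms on the line $s=\bar s_1$.

These laminates form *family D*. They have phase masses $m_i$, attain (3), and all have the same mean trace $\sum m_i\bar s_i$.

The equation in (17) defines an arc of a convex hyperbola, on which $u+v$ is least at $u=v$. So the parameter set, if nonempty, is connected and contains points with $u=v$. At such points, $\eta=0$ and $\eta=1$ give opposite values of $d$. The intermediate value theorem gives:

**(D)** *If a member of family D has mean ratio $d/s=\omega_1\ge0$, then $U_*=\widetilde U$ is given by (3) for all ratios in $[0,\omega_1]$.*

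### Family A

Let phase 3 be void. For $x\ge y\ge0$ put
$$N(z)=\min_{0<a,b\le1,\ ab\le m_2}\Big(\frac xa+\frac yb\Big)=\begin{cases}x+y/m_2,&y\le m_2x,\\ 2\sqrt{xy/m_2},&y\ge m_2x.\end{cases}$$
This function is continuous. For fixed $s$, it is nonincreasing in $d$.

**(A)** *If $x\ge y\ge0$, $s=m_1+\gamma m_2$ and $N(z)\le\gamma$, then $U_*=\widetilde U$ is given by (4).*

*Proof.* Take $\beta=\beta_*$ and $j=3$. By (7), $\psi\equiv0$, so $(X,Y)\equiv(\gamma,0)$. Here
$$\lambda_1=\tfrac12(K_1+L_1),\qquad \lambda_2=\gamma\lambda_1,\qquad \lambda_3=0.$$
As $T\to t_{\max}$, $B_T$ tends to $B=(K_1+L_1)s-2L_2xy$. Since $x\le N(z)\le\gamma$, Proposition 8 gives $\widetilde U(z)\ge B(z)-\sum m_i\lambda_i$. This is the right side of (4).

For attainment, choose $a,b\in(0,1]$ with $ab\le m_2$ and $x/a+y/b=\gamma$. Split $z$ into $(x/a,y/b)$, $(x/a,0)$, $(0,y/b)$ and $0$. Assign the first atom, which has mass $ab$, to phase 2, and the last to void.

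Split each uniaxial atom along its axis into phase 1 at magnitude $1$, phase 2 at magnitude $\gamma$, and void. Take phases 1 and 2 in the ratio $m_1:(m_2-ab)$. This is possible because the atoms have magnitude at most $\gamma$.

Together, the uniaxial atoms contribute $s-ab\gamma=m_1+(m_2-ab)\gamma$ to the mean trace. So the phase masses are correct. Finally, $W_i=B$ at every atom, so the bound is attained. ∎

## 6. Proof of Theorem 1

In each case we match a lower bound for $\widetilde U$ with a limit laminate. Both are carried to the problem with $K_i\leftrightarrow L_i$ by $A\mapsto A\operatorname{diag}(1,-1)$. This map exchanges $s$ and $d$, and replaces $\omega_*$ by $1/\omega_*$. It therefore suffices to treat $\omega\le\omega_*$. By homogeneity, we may also rescale $z$.

**Case (a).** We have $z_\beta\in\Pi\cap\overline{C_T}$. Apply Proposition 8, Proposition 10 and Lemma 9.

**Case (b).** By Lemma 6, $\Delta>0$ for all $\beta$. Let $\beta\uparrow L_1$ along a sequence with constant $j$. We show that a subsequence of the laminates of Proposition 10 converges to a member of family D. Its ratio is then at least $\omega$, and (D) applies.

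Initially $\delta_0=O(L_1-\beta)$ and $\ell=O\big((L_1-\beta)^{-1}\big)$. So $\theta(0)\to0$. Both $\kappa$ and $\ell$ are bounded below for $\alpha$ near $L_1$, and $\theta(T)\ge0$. Hence $T\to0$.

By (2), uniformly on $[0,T]$, we have $\delta\to0$ and $\sigma-\sigma_0\to0$. So phase 2 concentrates at $(\bar X,\bar X)$, phase 3 at $(\bar Y,\bar Y)$, and phase 1 on the line $s=\bar s_1$. The supports remain bounded, since $|Y|\le X$.

Also, $w\ge\sigma\kappa/2$ is bounded below, and $nV/V(0)\le1$. By (8), the mass of phase $j$ added along the staircase is at most
$$|X(T)-X(0)|/\min w\to0 .$$

- If $j=3$, then $h\to\bar\mu>0$ and $Y(T)-Y(0)\to0$. So the added mass of phase 2 also tends to $0$. Any limit is a core with $m'=0$.
- If $j=1$, the staircase tends to a nucleus together with some phase 2 at $(\bar X,\bar X)$. The last step adds only one phase. If it adds phase 2, the limit is a core with $u=0$ and $m'=0$. If it adds phase 1, the limit is a core with $u=0$, coated with $\eta=1$.

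In all cases the limit belongs to family D.

**Case (c).** We first show that $\omega(\beta)\le\omega$ for all $\beta$. If $\omega>0$, then $\omega(\beta)$ never equals $\omega$, because (a) fails. Since (b) also fails, continuity gives the claim. If $\omega=0$, then $\Delta$ never vanishes and is negative somewhere. Hence $\Delta<0$ and $\omega(\beta)=0$ throughout.

Now let $\beta\downarrow\beta_*$ along a sequence with constant $j$. By (5), $\psi(0)\to0$.

*Suppose phase $j$ is not void.* By (7), $\psi'$ is bounded above by a negative constant for $\alpha$ near $\beta_*$. Since $\psi(T)>0$, we get $T\to0$. Thus $\theta(T)>0$ eventually, and no reflected copy occurs. Each phase concentrates at $z_i^*$, so
$$z_\beta\to z_*,\qquad \omega(\beta)\to\omega_*. \tag{18}$$
It follows that $\omega=\omega_*$. The points $z_i^*$ share their $y$-coordinate, so $\sum m_i[z_i^*]$ is a laminate. By (10), it attains the bound of Proposition 8 with $\beta=\beta_*$ and $T=0$.

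*Suppose $j=3$ and phase 3 is void.* Then $\psi$ is constant in $t$, $r_2\equiv m_2$, and $Y\equiv0$. Since $k_2=(K_2+L_2)\cos^2\varphi$ and $\theta=\varphi-\psi$,
$$s_2=\frac{R}{\sqrt{K_2+L_2}}\,(\cos\psi+\tan\varphi\,\sin\psi).$$
The angle $\varphi$ decreases from a value bounded away from $\pi/2$, and $\psi\to0$. Hence $s_2(T)/s_2(0)\to1$, so $s_2(T)\to\gamma$.

Let $\hat z$ be the load with ratio $\omega(\beta)$ and trace $m_1+m_2s_2(T)$. We claim that $N(\hat z)\le s_2(T)$.

- If $\Delta\ge0$, averaging the trace over the laminate shows that $\hat z=z_\beta=(ax_2,by_2)$. Since $ab=m_2$, the claim follows.
- If $\Delta<0$, then $a=\frac12(1+m_2-r_3)<\sqrt{m_2}$ and $2X=s_2(T)$. The measure $\nu^T$ consists of phase 1 at $(1,0)$ and void. Therefore
$$m_1=(1-m_2-r_3)X\le(\sqrt{m_2}-m_2)\,s_2(T).$$
Since $\hat z$ is hydrostatic, $N(\hat z)=s(\hat z)/\sqrt{m_2}\le s_2(T)$.

Passing to a subsequential limit, the hypothesis of (A) holds at some ratio not exceeding $\omega$. By the monotonicity of $N$, it holds at ratio $\omega$. This gives (4). ∎

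## 7. Proofs of the consequences

### Proof of Theorem 2

The fields in a finite-rank laminate form a finitely supported measure $\nu$ on matrices, obtained by rank-one splittings. Such a measure satisfies Jensen's inequality for every quasiconvex function. Suppose $\nu$ is optimal and has mean $z_\beta$.

Equality must then hold throughout the proof of Proposition 8. So $F=W_i$ at every atom of phase $i$, and $\int F\,d\nu=F(z_\beta)$. Put
$$J(X,Y)=\int G_{X,Y}\,d\nu-G_{X,Y}(z_\beta).$$
By Lemma 7, $J\ge0$ on the open set $\{X>|Y|\}$, which contains the curve $(X(t),Y(t))$. By (14) and continuity, $J$ vanishes on this curve.

By (10) and (13), each atom $A$ of a phase $i\in\{2,j\}$ has $\pi(A)=z_i(t_A)$ for some $t_A\in[0,T]$. The strict inequalities in Proposition 8 show that the atoms of the remaining phase have $\pi(A)\notin C_0$.

Choose $t\in(0,T)$ different from all the $t_A$. Since phase $j$ is not void, both $\varepsilon X$ and $Y$ are strictly increasing. Hence every $\pi(A)$ lies either in $C_t$ or outside $\overline{C_t}$, and $z_\beta\in C_t$. Let $M$ be the mass of the atoms with $\pi(A)\in C_t$. Then $M\le1-m_{4-j}<1$.

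Near $(X(t),Y(t))$, the function $J$ is therefore an affine function plus $\varepsilon(M-1)XY$. Such a function has no local minimum. This is a contradiction. ∎

**Remark.** Let phase 3 be elastic, let the load be hydrostatic, and suppose
$$m_1<2\bar\mu(\sqrt{m_2}-m_2).$$
This is the range below the Gibiansky–Sigmund threshold. Here (17) has no solution, so case (b) is excluded. Thus case (a) holds with $\theta(T)=0$ and $T>0$, and no finite-rank laminate is optimal. The proof applies equally to conductors. It shows that the finite-rank optimality asserted in [C] cannot hold in this range when all three conductivities are finite. There is no conflict when the third conductor is ideal.

### Proof of Corollary 3

By the mirror symmetry, it suffices to treat $\varrho\ge0$.

(i) After normalizing the trace, region A of [CD] is exactly the condition $N(z)\le\gamma$. So (A) applies.

In regions B and C, rescale the laminate of [CD] so that phase 1 lies at $(1,0)$, and in region B also at $(0,1)$. Phase 2 lies at one point $z_2$ with $x_2\ge y_2>0$, and $x_2=y_2$ in region B. The mean satisfies $0\le y\le x\le x_2$. In both regions, the translation parameter $\alpha\in(L_1,L_2)$ of [CD] is the solution of
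$$k_2s_2+l_2d_2=K_1+L_1 .$$

Start from $\sigma=k_2s_2$, $\delta=l_2d_2$ and run the flow (2) with $j=3$ backwards. The angle $\psi>0$ is constant, so $\theta=\varphi-\psi$ lies in $(0,\pi/2)$ at all earlier times. Since $Y=0$, (6) shows that $\sigma+\delta=K_1+L_1$ throughout.

At the start $\sigma<k_1$, whereas at $\alpha=-K_1$ we have $\sigma>0=k_1$. So $\sigma=k_1$ at some intermediate value $\beta$. There $l_1=\delta>0$ and $h>0$, so $\beta\in(\beta_*,L_1)$.

Thus $z_2=z_2(T)$ on the flow from $\beta$, and Proposition 8 applies. We have $B_T(1,0)=\sigma+\delta=W_1(1,0)$. The same equality holds at $(0,1)$ in region B, where $\delta(T)=0$. So $W_i=B_T$ at every atom of the laminate of [CD], and that laminate is optimal.

(ii) For $\beta$ near $\beta_*$ we have $\mu<m_1/(m_1+m_3)$. Hence $j=1$ and $T>0$. Then $Y(T)>0$, so $\omega(\beta)<1$. By (18), $\omega(\beta)\to1$ as $\beta\downarrow\beta_*$. By continuity these ratios cover all sufficiently small $\varrho>0$, and Theorem 2 applies. ∎

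### Proof of Corollary 4

We use the following standard facts [M]. The G-closure at fixed fractions is compact, rotation invariant and stable under lamination. Its eigenvalues lie between the harmonic mean $c_h$ and the arithmetic mean $c_a$, and it contains $\operatorname{diag}(c_h,c_a)$. By plane duality, inverting the phase conductivities inverts the eigenvalues.

Let $\mathcal G$ be its set of eigenvalue pairs, in both orders. For $K_i=L_i=c_i$, the energy $U_i(A)$ is $c_i$ times the squared Frobenius norm. Hence Theorem 1 gives
$$\min_{g\in\mathcal G}\,(g_1x^2+g_2y^2)=\widetilde U(x,y)=U_c(x,y).$$
Together with duality, this proves necessity.

Laminating two diagonal tensors along an axis averages one entry arithmetically and the other harmonically. So $\mathcal G+[0,\infty)^2$ is closed and convex. If $g$ satisfies the first family of inequalities, separation gives $g^-\in\mathcal G$ with $g^-\le g$ componentwise. Dually, the second family gives $g^+\in\mathcal G$ with $g\le g^+$.

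Assume $g_1\le g_2$. Join $g^-$ to $(c_h,c_a)$, and $(c_h,c_a)$ to $g^+$, by lamination paths in $\mathcal G$. On the first path the first entry is at most $g_1$. On the second path the second entry is at least $g_2$.

By continuity, some point $\hat g$ on these paths has $\hat g_1\hat g_2=g_1g_2$. It satisfies $\hat g_1\le g_1\le g_2\le\hat g_2$. Laminating $(\hat g_1,\hat g_2)$ with $(\hat g_2,\hat g_1)$ preserves the product of the entries, and therefore passes through $g$. Thus $g\in\mathcal G$. ∎
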